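\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{oss}{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\D}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\Per}{\mathcal P}
\newcommand{\E}{\mathsf E}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{\large\textbf{ON THE SHARP INTERFACE LIMIT OF NONLOCAL\\
CAHN-HILLIARD-NAVIER-STOKES SYSTEMS}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We derive the two-phase Navier-Stokes equations with surface tension
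from the nonlocal Cahn-Hilliard-Navier-Stokes system by letting the interaction
range $\e$ and the mobility $m_\e$ tend to zero. We work with weak solutions on
the two- or three-dimensional torus, and the fluids may have different
viscosities and densities. At fixed temperature, convergence to a classical flow
with nonconstant interfacial area holds if and only if $m_\e/\e^3\to\infty$. If
the temperature in the Giacomin-Lebowitz free energy also tends to zero, however
slowly, no lower bound on the mobility is needed. In both regimes, subsequences
converge to dissipative solutions on arbitrary time intervals, and convergence of
the energies is assumed only at the initial time. The main tool is a linear bound
on the defect of the nonlocal capillary stress in terms of the defect of the
energy.
\end{abstract}

\section{Introduction}

Two viscous incompressible fluids whose molecules interact over a distance
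$\e>0$ can be described by the diffuse interface system
\begin{align}
&(\rho u)_t+\dv\big(u\otimes(\rho u-\rho'\mathbf j)\big)
 -2\dv(\nu(\vp)Du)+\nabla\pi=\mu\nabla\vp,\qquad \dv u=0,\label{s1}\\
&\vp_t+u\cdot\nabla\vp=\dv\mathbf j,\qquad
 \mathbf j=m_\e M(\vp)\nabla\mu,\label{s2}\\
&\e\mu=a\vp-J_\e*\vp+F'(\vp).\label{s3}
\end{align}
We pose it on the flat torus $\Omega=\mathbb T^d$, $d=2,3$. The unknowns are the
velocity $u$, the pressure $\pi$ and the concentration difference $\vp$. The
kernel is $J_\e=\e^{-d}J(\cdot/\e)$, with $a=\int J$, and $F$ has two wells
$\pm\beta$. The density $\rho=\rho(\vp)$ is affine, $\nu$ is the viscosity and
$m_\e M$ is the mobility. Constant $\rho$ gives the nonlocal model H. The general
case is the nonlocal counterpart of the model in \cite{AGG}.

For fixed $\e$ much is known. Weak solutions were constructed in
\cite{CFG,FG,FGR,Fr}. Frigeri, Gal and Grasselli \cite{FGG} obtained uniqueness
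results and exponential attractors in dimension two, and \cite{GGGP} treats
strong solutions with unmatched densities. The purpose of the system, however, is
to represent two immiscible fluids with surface tension. As $\e$ and $m_\e$
vanish, one should recover the free boundary problem
\begin{align}
&\rho_\pm(v_t+v\cdot\nabla v)-2\nu_\pm\dv Dv+\nabla p=0,\quad\dv v=0
 &&\text{in }\Omega^\pm(t),\label{f1}\\
&[v]=0,\quad[2\nu Dv-p\,\mathrm{Id}]n=\sigma(\dv_\Gamma n)n,\quad V=v\cdot n
 &&\text{on }\Gamma(t).\label{f2}
\end{align}
Here $\rho_\pm=\rho(\pm\beta)$ and $\nu_\pm=\nu(\pm\beta)$. The normal $n$ points
into $\Omega^+$, $V$ is the normal velocity, and $[g]=g^+-g^-$. To our knowledge
this limit has not been proved for \eqref{s1}--\eqref{s3}, for any choice of
$m_\e$.

Without flow, interface motion was derived formally in \cite{GL2}, and the free
energy is known to $\Gamma$-converge to the perimeter \cite{AB2}. The result of
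\cite{AHM} on the nonlocal Allen-Cahn equation passes through the local equation.
That route is closed here, because the range of the kernel and the width of the
interface have the same order.

More is known about local models. Abels and Lengeler \cite{AL} considered the
local Cahn-Hilliard-Navier-Stokes system with $m_\e=\e^\alpha$. They obtained
varifold solutions in the limit for $\alpha<1$, and a violation of the
Young-Laplace law for $\alpha>3$. Computations point to $0<\alpha<3$ as the range
in which the classical flow is recovered \cite{DSB}. Constant mobility leads to a
different limit (see \cite{AM}). Convergence to classical solutions of
\eqref{f1}--\eqref{f2} has been proved for Navier-Stokes/Allen-Cahn systems:
by Abels, Fischer and Moser \cite{AFM} for $0<\alpha<2$ with equal densities and
viscosities, and in \cite{AFeM} for $\alpha=1/2$, $d=2$ and different viscosities.

We prove the following for weak solutions with well-prepared data and $m_\e\to0$.
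\begin{itemize}
\item For a fixed regular or singular potential, they converge to the classical
solution of \eqref{f1}--\eqref{f2}, for as long as it exists, provided that
$m_\e\gg\e^3$. This condition is necessary for every flow whose interfacial area
is not constant (Theorem~\ref{main}).
\item For the Giacomin-Lebowitz free energy at temperature $\theta_\e\to0$, they
converge with no relation at all between $\e$, $m_\e$ and $\theta_\e$
(Theorem~\ref{main}).
\item In both cases, subsequences converge to dissipative solutions on arbitrary
time intervals, from any initial phase of finite perimeter
(Theorem~\ref{global}).
\end{itemize}

The difficulty lies in the capillary stress. Stretching the transition layer
changes the stress to first order and the energy only to second order. The
stress error is then of the size of the square root of the energy error, which is
too large for a Gronwall argument. The local theory overcomes this through the
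discrepancy estimate of \cite{Ch} or the Modica-Mortola structure \cite{AFM}, and
both rely on the gradient form of the energy. We prove instead that the stress
defect of almost critical points of the nonlocal energy is bounded
\emph{linearly} by their energy defect (Theorem~\ref{defect}). The limits
obtained in this way are not known to be varifold solutions, so the uniqueness
theorem of Fischer and Hensel \cite{FH} does not apply to them. We extend it to
the larger class.

Section~\ref{setup} fixes the assumptions. The stress is studied in
Section~\ref{stress}, and the limit is taken in Section~\ref{limit}.
Section~\ref{ws} deals with weak-strong uniqueness, and Section~\ref{conv}
contains the main theorem.

\section{Functional setup and preliminary results}\label{setup}

We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and scalar product of
$L^2$, and $\|\cdot\|_{-1}$ for the norm of $H^{-1}$. The spaces $G_{div}$ and
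$V_{div}$ consist of the solenoidal fields in $L^2(\Omega)^d$ and
$H^1(\Omega)^d$, and $\mathbb P$ is the Leray projection. We set
$(\nabla u)_{ij}=\partial_ju_i$ and denote its symmetric part by $Du$. A
\emph{test field} is a solenoidal $\zeta\in W^{1,\infty}(0,T;C^2(\Omega)^d)$. For
$\chi\in BV(\Omega;\{0,1\})$ we write $\nabla\chi=n_\chi|\nabla\chi|$ and
$\Per(\chi)=|\nabla\chi|(\Omega)$. The values of $\rho$ and $\nu$ at
$\beta(2\chi-1)$ are $\rho_\chi$ and $\nu_\chi$. We put $\sgn0=1$, and $\e$ runs
through a sequence tending to zero.

Our assumptions are the following.
\begin{description}
\item[(H1)] $J\in C_c^\infty(B_1)$ is radial and nonnegative, and $J(0)>0$.
\item[(H2)] $I=\R$ or $I=(-1,1)$, and $F\in C^3(I)\cap C(\overline I)$. There are
$0<\beta\in I$ and $c_0>0$ such that
\[
F(\pm\beta)=0,\qquad F(s)\ge c_0(|s|-\beta)^2,\qquad F''(s)+a\ge c_0
\qquad\forall s\in I.
\]
\item[(H3)] If $I=\R$, then $|F'|\le C(1+F)$. If $I=(-1,1)$, then
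$F'(s)\to\pm\infty$ as $s\to\pm1$.
\item[(H4)] $\nu,M\in C(\overline I)$ are bounded, $\inf\nu>0$ and $M>0$ on $I$.
If $I=\R$, then $\inf M>0$. The function $\rho$ is affine and $\inf_I\rho>0$, so
it is constant if $I=\R$.
\end{description}
They allow $F(s)=(s^2-1)^2$ when $a>4$. They also allow, with constant or
degenerate mobility, the logarithmic potential
\begin{equation}\label{log}
F(s)=\frac\theta2\big((1+s)\log(1+s)+(1-s)\log(1-s)\big)-\frac{\theta_c}2s^2+c,
\qquad0<\theta<\theta_c<a+\theta,
\end{equation}
where $c$ is chosen so that $\min F=0$. The lattice gas of \cite{GL1} corresponds
to $\theta_c=a$. Its low temperature limit $\theta=\theta_\e\to0$ is covered by
the following alternative to (H2)--(H3).
\begin{description}
\item[(H5)] $I=(-1,1)$, $\beta=1$, and $F=F_\e\in C^2(I)\cap C(\overline I)$ is
nonnegative and converges uniformly to $a(1-s^2)/2$.
\end{description}
We consider two regimes:
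\begin{description}
\item[(A)] (H1)--(H4) hold, $m_\e\to0$ and $\e^3/m_\e\to0$;
\item[(B)] (H1), (H4) and (H5) hold, and $m_\e\to0$.
\end{description}

For a kernel $K$ on $\R^{d-1}\times\R$, let $\bar K(r)=\int K(\eta,r)\,d\eta$ be
its marginal. On the class $\mathcal A$ of functions $f:\R\to\overline I$ with
$f-\beta\sgn\in L^2(\R)$, define
\[
\E(f)=\int_\R\mathsf e(f)\,ds,\qquad
\mathsf e(f)(s)=F(f(s))+\frac14\int\bar J(r)\big(f(s+r)-f(s)\big)^2dr.
\]
The surface tension is $\sigma=\inf_{\mathcal A}\E$ under (H2), and
$\sigma=\int J(z)|z_d|\,dz$ under (H5). The energy density and the capillary
stress of $\vp$ are
\begin{align*}
e_\e(x)&=\frac{F(\vp(x))}\e
 +\frac1{4\e}\int J(z)\big(\vp(x+\e z)-\vp(x)\big)^2dz,\\
(S_\e)_{ik}(x)&=\frac1{4\e}\int\partial_i(z_kJ)(z)
 \big(\vp(x+\e z)-\vp(x)\big)^2dz.
\end{align*}
The matrix $S_\e$ is symmetric. We set $E_\e(\vp)=\int_\Omega e_\e$.

\begin{defn}
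A \emph{weak solution} of \eqref{s1}--\eqref{s3} is a pair
\[
u\in L^\infty(0,T;G_{div})\cap L^2(0,T;V_{div}),\qquad
\vp\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1),
\]
with $\vp\in I$ a.e., which has the following properties. With
$\e\nabla\mu:=(a+F''(\vp))\nabla\vp-\nabla J_\e*\vp$, equation \eqref{s2} and its
initial condition hold in the sense of distributions. For every test field
$\zeta$ and a.e.\ $t$,
\begin{multline}\label{mom}
\Big[\int\rho u\cdot\zeta\Big]_0^t=\int_0^t\!\!\int\Big(\rho u\cdot\zeta_t
+u\cdot\big((\rho u-\rho'\mathbf j)\cdot\nabla\big)\zeta\\
-2\nu Du:D\zeta+\frac1\e\vp(\nabla J_\e*\vp)\cdot\zeta\Big),
\end{multline}
\begin{equation}\label{en}
\Big[\frac12\int\rho|u|^2+E_\e(\vp)\Big]_0^t
+\int_0^t\!\!\int\big(2\nu|Du|^2+m_\e M|\nabla\mu|^2\big)\le0.
\end{equation}
The values at time $0$ are those of the data $[u_{0\e},\vp_{0\e}]$. These data
are \emph{well prepared} for $[u_0,\chi_0]$ if $u_{0\e}\to u_0$ in $G_{div}$,
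$\vp_{0\e}\to\beta(2\chi_0-1)$ in $L^2$, and
$E_\e(\vp_{0\e})\to\sigma\Per(\chi_0)$.
\end{defn}

\begin{oss}
Our results concern every family of weak solutions. For constructions, written
for bounded domains, see \cite{CFG,FG,FGR,Fr}. Under (H2), well-prepared data
exist for every $\chi_0\in BV$ by \cite{AB2}. For \eqref{log} in regime (B) one
can take $\vp_{0\e}=\beta_\e(2\chi_0-1)$, where $\pm\beta_\e$ are the wells of
$F_\e$.
\end{oss}

We record three elementary facts. First, for $|z|\le1$ and every Borel set $O$,
\begin{equation}\label{range}
\frac1\e\int_O\big(\vp(x+\e z)-\vp(x)\big)^2dx\le C\int_{O+B_{2\e}}e_\e .
\end{equation}
Indeed, $J\ge c>0$ on some ball $B_{2r}$. If $|z|\le r$, compare both values with
$\vp(x+\e y)$ and average over $y\in B_r$. A longer $z$ is split into equal steps.
The same argument applies to $\E$.

Second, for solenoidal $\zeta\in C^2$, symmetrization and \eqref{range} give
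\begin{align}
\frac1\e\int\vp(\nabla J_\e*\vp)\cdot\zeta
&=-\frac1{4\e}\iint\big(\vp(x)-\vp(y)\big)^2\,
 \nabla J_\e(x-y)\cdot\big(\zeta(x)-\zeta(y)\big)\notag\\
&=-\int S_\e:\nabla\zeta+O\big(\e E_\e(\vp)\|\zeta\|_{C^2}\big).\label{force}
\end{align}

Third, bounded energy yields compactness. Let $E_\e(\vp)\le C$, and let $p$ be
the truncation of $\vp$ at $\pm\beta/2$. For small $\e$ we have $F\ge c$ on
$[-\beta/2,\beta/2]$, so
\[
|p(x)-p(y)|\le C\big((\vp(x)-\vp(y))^2+F(\vp(x))+F(\vp(y))\big).
\]
Thus $\|p(\cdot+\e z)-p\|_{L^1}\le C\e$ for $|z|\le1$. Moreover
$|\vp-2p|\le\big||\vp|-\beta\big|$, which tends to zero in $L^2$. Hence,
uniformly in $\vp$,
\begin{equation}\label{comp}
\|J_\e*p\|_{BV\cap L^\infty}\le C,\qquad\|\vp-2J_\e*p\|\to0.
\end{equation}
Such sequences are therefore precompact in $L^2$, and their limits have the form
$\beta(2\chi-1)$ with $\chi\in BV(\Omega;\{0,1\})$.

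\section{Capillary stress and energy defect}\label{stress}

The result of this section is static.

\begin{thm}\label{defect}
Assume (H1), (H4) and either (H2)--(H3) or (H5). Let
$\vp_\e\to\beta(2\chi-1)$ in $L^2$, with $E_\e(\vp_\e)$ bounded.
\begin{itemize}
\item[(i)] We have $\liminf E_\e(\vp_\e)\ge\sigma\Per(\chi)$.
\item[(ii)] In the case (H2)--(H3), suppose also that $\vp_\e\in H^1$,
$\vp_\e\in I$ a.e., and
\begin{equation}\label{crit}
\e^3\int M(\vp_\e)|\nabla\mu_\e|^2\to0.
\end{equation}
Then, in either case, every $A\in C^1(\Omega)^{d\times d}$ satisfies
\[
\Big|\int A:S_\e+\sigma\int A:n_\chi\otimes n_\chi\,d|\nabla\chi|\Big|
\le\Lambda\|A\|_{L^\infty}\big(E_\e(\vp_\e)-\sigma\Per(\chi)\big)+o(1).
\]
The constant $\Lambda$ depends only on $J$ and, under (H2), on $F$.
\item[(iii)] In the case (H2)--(H3), if $E_\e(\vp_\e)\to\sigma\Per(\chi)$, then
\[
\frac1\e\int\Psi(\vp_\e)\to\Per(\chi)\int_\R\Psi(q)
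\qquad\forall\Psi\in C_c^\infty(-\beta,\beta),
\]
where $q$ is the profile of Lemma~\ref{front}.
\end{itemize}
\end{thm}

For a fixed potential, part (i) is due to Alberti and Bellettini \cite{AB2}. The
essential statement is (ii). We assume (H1)--(H4) until Subsection~\ref{cold}.

\subsection{Planar fronts}

For a function $g$ on $\R$ we write $g_h=g(\cdot-h)$. Optimal profiles and their
linear stability were studied in \cite{AB1,DOPT}. We prove the version that we
need.

\begin{lem}\label{front}
The infimum $\sigma$ is positive. The minimizers of $\E$ are the translates of a
function $q\in C^2(\R)$ with $q(0)=0$ and $q'>0$, and $q',q''$ decay
exponentially. For all $f\in\mathcal A$,
\begin{equation}\label{stab}
\E(f)-\sigma\ge c\min\Big\{1,\min_h\|f-q_h\|^2\Big\},\qquad
\E(f)-\sigma\ge\int_{\{|f|>\beta\}}F(f).
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1: compactness.} Truncation at $\pm\beta$ gives the second inequality.
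It also shows that a minimizing sequence $f_k$ can be changed by $o(1)$ in $L^2$
so that $|f_k|\le\beta$. Put $g_k=\bar J*f_k/a$. By Jensen's inequality and (H2),
\begin{equation}\label{jensen}
(f_k-g_k)^2+(|g_k|-\beta)^2+(f_k-\beta\sgn g_k)^2\le C\mathsf e(f_k).
\end{equation}
The $g_k$ are equi-Lipschitz and tend to $\pm\beta$ at $\pm\infty$. So each point
of $\{|g_k|\le\beta/2\}$ has energy at least $c$ in its unit neighborhood. Hence
$\sigma>0$. Along a subsequence, this set splits into finitely many clusters with
bounded diameters and diverging mutual distances. Across one of them $g_k$ passes
from negative to positive values, and we translate that cluster to the origin. By
\eqref{jensen}, $\limsup_k\|f_k-\beta\sgn\|_{L^2(-R,R)}\le C$ for every $R$. A
weak$^*$ limit $f$ therefore belongs to $\mathcal A$.

Given a large $R$, choose $R_k\in[R,2R]$ such that the integral of $(f_k-f)^2$
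over $\{||s|-R_k|<2\}$ is at most $C/R$. Set $w_k=(f_k-f)1_{\{|s|<R_k\}}$. For
large $k$,
\[
\E(f+w_k)\le\int_{|s|<2R}\mathsf e(f_k)+o_R(1),
\]
where $o_R(1)\to0$ as $R\to\infty$. On the other hand, (H2) gives
\[
\E(f+w_k)\ge\E(f)+\big(af-\bar J*f+F'(f),w_k\big)
+\frac{c_0}2\|w_k\|^2-\frac12(\bar J*w_k,w_k).
\]
Both scalar products tend to zero, since $w_k\rightharpoonup0$ with bounded
supports. Thus
\[
\E(f)+\limsup_k\Big(\int_{|s|>2R}\mathsf e(f_k)
+\frac{c_0}2\|f_k-f\|_{L^2(-R,R)}^2\Big)\le\sigma+o_R(1).
\]
It follows that $f$ is a minimizer and that there is no other cluster. Using
\eqref{jensen} for the tails, we get $\|f_k-f\|\to0$.

\emph{Step 2: the profile.} A minimizer $q$ satisfies $|q|\le\beta$ and
$aq+F'(q)=\bar J*q$, so it is of class $C^2$. Two ordered solutions of this
equation that touch must coincide, because $\bar J\ge0$ and $\bar J(0)>0$. Since
$\E(f\vee g)+\E(f\wedge g)\le\E(f)+\E(g)$, the maximum of two minimizers is a
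minimizer. Hence two minimizers that agree at one point are equal. This gives
uniqueness up to translation. It also shows that $q$ is injective, hence
increasing.

The identity $(a+F''(q))q'=\bar J*q'$ now yields $q'>0$. As
$F''(\pm\beta)\ge2c_0$, it also yields
$q'(s)\le\frac a{a+c_0}\sup_{|t-s|\le1}q'(t)$ for large $|s|$. So $q'$ decays
exponentially, and so does $q''$ by differentiation.

\emph{Step 3: stability.} The operator $\LL=a+F''(q)-\bar J*{}$ satisfies
\[
(\LL\psi,\psi)=\frac12\iint\bar J(s-t)q'(s)q'(t)
\Big(\frac{\psi(s)}{q'(s)}-\frac{\psi(t)}{q'(t)}\Big)^2ds\,dt.
\]
It is thus nonnegative, with kernel $\R q'$. Let $\psi_k\rightharpoonup0$ and
$\|\psi_k\|=1$. Then $\bar J*(\psi_k1_{(-R,R)})\to0$ in $L^2$. Since
$a-\bar J*{}$ is nonnegative and $F''(q)\ge c_0$ outside $(-R,R)$ for large $R$,
we get $\liminf(\LL\psi_k,\psi_k)\ge c_0$. Consequently $\LL$ is coercive on the
orthogonal complement of $q'$.

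By Step 1, it remains to consider $f=q+\psi$ with $\psi\perp q'$ and $\|\psi\|$
small. Write $\psi=\psi_1+\psi_2$ with $\psi_2=\psi1_{\{|\psi|>\tau\}}$. Then
\[
\|\bar J*\psi_2\|+|(\psi_1,q')|\le C\|\psi_2\|_{L^1}\le C\|\psi\|^2/\tau.
\]
For small $\tau$, Taylor's formula and (H2) give
\[
2(\E(f)-\sigma)\ge(\LL\psi_1,\psi_1)-C\tau\|\psi_1\|^2
+c_0\|\psi_2\|^2-C\|\psi\|^3/\tau.
\]
We conclude by taking first $\tau$ and then $\|\psi\|$ small.
\end{proof}

We turn to fronts on a cylinder $Y\times\R$, where
$Y=(\R/2L\mathbb Z)^{d-1}$ and $L\ge1$. Points are written $x=(y,s)$, and
$\av{\cdot}$ is the average over $y\in Y$. Let $\vp$ have finite energy and equal
$\beta\sgn s$ for $|s|\ge L$. Define
\[
Q[K]=\frac14\av{\iint K(z)\big(\vp(x+z)-\vp(x)\big)^2dz\,ds},
\]
\[
\D=Q[J]+\av{\int F(\vp)\,ds}-\sigma,\qquad S_{ik}=Q[\partial_i(z_kJ)].
\]
We view $\vp$ as the family of lines $f^y=\vp(y,\cdot)\in\mathcal A$. Put
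$X(y)=\E(f^y)-\sigma$, and let $\delta_\eta$ denote the increment from $y$ to
$y+\eta$. Fix a small $\kappa>0$. A line is \emph{good} if $X(y)\le\kappa$, and
\emph{bad} otherwise. By \eqref{stab}, on good lines we can write, measurably in
$y$,
\[
f^y=q_{h(y)}+\psi^y,\qquad\|\psi^y\|^2\le CX(y).
\]
On bad lines $1+\E(f^y)\le CX(y)$. Finally, set $G(s)=sq'(s)$.

\begin{lem}\label{cyl}
With constants independent of $L$ and $\vp$, we have $\D\ge0$ and
\begin{gather}
\av X+\sup_{|\eta|\le1}\av{\|\delta_\eta f\|_{-1}^2}\le C\D,\label{tang}\\
S=-\Big(\sigma+\av{1_{\rm good}\,\big((\LL G)_h,\psi\big)}\Big)e_d\otimes e_d
+O(\D).\label{Scyl}
\end{gather}
\end{lem}

\begin{proof}
\emph{Step 1: a lower bound.} For each $s$, let $\vp^*(\cdot,s)$ be the
increasing rearrangement of $\vp(\cdot,s)$ on $(0,1)$. By the Hardy-Littlewood
inequality,
\[
\av{\big(\vp(y+\eta,t)-\vp(y,s)\big)^2}
\ge\int_0^1\big(\vp^*(\alpha,t)-\vp^*(\alpha,s)\big)^2d\alpha.
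\]
So every nonnegative measure $K$ with marginal $\bar J$ satisfies
\begin{equation}\label{lower}
Q[K]+\av{\int F(\vp)\,ds}\ge\int_0^1\E(\vp^*(\alpha,\cdot))\,d\alpha\ge\sigma.
\end{equation}
In particular $\D\ge0$.

\emph{Step 2: proof of \eqref{tang}.} Let $K^\flat$ be the measure carried by the
axis $\{\eta=0\}$ with density $\bar K$. Expanding the square and averaging in
$y$, we find
\begin{align}
Q[K]-Q[K^\flat]&=\frac14\int
 \av{\big(\delta_\eta f,K(\eta,\cdot)*\delta_\eta f\big)}d\eta
 &&\text{if $K(\eta,r)$ is even in $r$},\label{even}\\
Q[K]&=-\frac12\int\av{\big(\delta_\eta f,K(\eta,\cdot)*f\big)}d\eta
 &&\text{if $K(\eta,r)$ is odd in $r$}.\label{odd}
\end{align}
Choose $K_0=k_1(\eta)k_2(r)\le J$, where $k_1\ge0$ is an even bump function and
$k_2=(r_0-|r|)_+^2$. Applying \eqref{lower} to $J-K_0+K_0^\flat$ gives
$Q[K_0]-Q[K_0^\flat]\le\D$. Moreover
\[
\hat k_1(0)-\hat k_1(k)\ge c\min\{|k|^2,1\},\qquad
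\hat k_2(l)=\frac{4(r_0l-\sin r_0l)}{l^3}\ge\frac c{1+l^2}.
\]
Plancherel's theorem in \eqref{even} then bounds the second term of \eqref{tang}.
In turn, \eqref{even} gives
\begin{equation}\label{flat}
|Q[K]-Q[K^\flat]|\le C_K\D\qquad
\text{for all $K\in C_c^\infty(B_1)$ even in $r$}.
\end{equation}
The choice $K=J$ yields $\av X\le C\D$.

\emph{Step 3: the entries with even kernel.} If $i,k<d$, the kernel
$\partial_i(z_kJ)$ is even in $r$ and has zero marginal. So $S_{ik}=O(\D)$ by
\eqref{flat}. Similarly $S_{dd}=\av{\mathsf s(f)}+O(\D)$, where
\[
\mathsf s(f)=\frac14\iint(r\bar J)'(r)\big(f(s+r)-f(s)\big)^2dr\,ds.
\]
The derivative of $\E(q(\cdot/t))$ at $t=1$ equals $\sigma+\mathsf s(q)$, and it
vanishes by minimality. Also
$(r\bar J)'*q=s\,\bar J*q'-\bar J*(sq')=\LL G$. Hence
\[
\mathsf s(q+\psi)=-\sigma-(\LL G,\psi)+O(\|\psi\|^2).
\]
On bad lines $|\mathsf s(f)|+\sigma\le CX$. This proves \eqref{Scyl} for
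$S_{dd}$.

\emph{Step 4: the entries with odd kernel.} For $i<d$, the kernel $K$ of $S_{id}$
is odd in $r$. We show that the integrand in \eqref{odd} is an exact increment,
up to quadratic errors. Fix $|\eta|\le1$, write $\delta=\delta_\eta$, and set
\[
\Theta(y)=\|\delta f\|_{-1}^2+X(y)+X(y+\eta),\qquad\av\Theta\le C\D.
\]
Call the pair $(y,y+\eta)$ \emph{regular} if both lines are good and
$|\delta h|\le1$. Since $\|q_h-q\|_{-1}\ge c\min\{|h|,1\}$, we have
\begin{equation}\label{pairs}
|\delta h|^2\le C\Theta\ \text{ on regular pairs},\qquad
1+\E(f^y)+\E(f^{y+\eta})\le C\Theta\ \text{ on the others}.
\end{equation}

To extend $h$ to bad lines, put $H(f)=\frac12\int(\sgn s-\sgn f(s))\,ds$. Recall
that $\|f-\beta\sgn f\|^2+\|f-\bar J*f/a\|^2\le C\E(f)$. Therefore
\[
|H(f)-H(g)|\le C\|\sgn f-\sgn g\|^2\le C\big(\|f-g\|_{-1}^2+\E(f)+\E(g)\big).
\]
As $H(q_h)=h$, we have $|H(f^y)-h(y)|\le C$ on good lines. On bad lines define
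$h(y)=H(f^y)$ and $\psi^y=0$. Then $|\delta h|\le C\Theta$ on all pairs that are
not regular.

Let $k=K(\eta,\cdot)$, $B=k*q\in H^2(\R)$, and
\[
\Pi(y)=-(q',B)\,h(y)+\big(\psi^y,B_{h(y)}\big).
\]
We claim that
\begin{equation}\label{null}
|(\delta f,k*f^y)-\delta\Pi|\le C\Theta.
\end{equation}
On a regular pair, $k*f^y=B_h+k*\psi^y$, and the second summand contributes
$O(\Theta)$. Taylor's formula gives
\[
(\delta f,B_h)=-(q',B)\,\delta h+\delta(\psi,B_h)
+O\big(|\delta h|^2+|\delta h|\,\|\psi^{y+\eta}\|\big),
\]
so \eqref{null} holds. On the other pairs, each term of \eqref{null} is
$O(\Theta)$. Here we use \eqref{pairs} and the bound
$\|k*f\|_{H^1}^2\le C\E(f)$, which follows from \eqref{range} because $k$ and $k'$
have zero integral. Since $\av{\delta\Pi}=0$, we conclude from \eqref{odd} that
$S_{id}=O(\D)$.
\end{proof}

The average left in \eqref{Scyl} measures the stretching of the profile. In
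general it is of order $\D^{1/2}$. Condition \eqref{crit} will reduce it to
order $\D$.

\subsection{Fixed temperature}

\begin{proof}[Proof of Theorem~\ref{defect} under (H2)--(H3)]
\emph{Step 1: localization.} We use the blow-up method of \cite{FM}. It suffices
to argue along subsequences, so let $e_\e$, $S_\e$ and $\Psi(\vp_\e)/\e$ converge
weakly$^*$ as measures. By \eqref{range} and $|\Psi|\le CF$, the limits of
$|S_\e|$ and $|\Psi(\vp_\e)|/\e$ are bounded by a multiple of the limit of $e_\e$.
This controls the parts that are singular with respect to $|\nabla\chi|$. Let
$e_0,S_0,\Psi_0$ be the densities of the three limits with respect to
$|\nabla\chi|$. We must show that, at $|\nabla\chi|$-a.e.\ point $x_0$,
\begin{equation}\label{dens}
e_0\ge\sigma,\qquad\Psi_0=\int\Psi(q)\ \text{ if }e_0=\sigma,\qquad
|S_0+\sigma n_\chi\otimes n_\chi|\le C(e_0-\sigma),
\end{equation}
the last under \eqref{crit}.

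At almost every $x_0$, the blow-ups of $\chi$ converge to a half-space, and those
of the three measures converge to $e_0,S_0,\Psi_0$ times the surface measure of
its boundary \cite[Chapters 2 and 3]{AFP}. Since $J$ is radial, we may rotate so
that $n_\chi(x_0)=e_d$. Put
\[
\Phi(x)=\vp_\e(x_0+\e x),\qquad\lambda=a\Phi-J*\Phi+F'(\Phi),\qquad
\mathcal C_L=(-L,L)^d.
\]
A diagonal argument gives radii $r_\e\to0$ with $R=r_\e/\e\to\infty$ and the
following properties. For any choice of $L\in[R,2R]$, the integrals over
$\mathcal C_L$ of the three densities of $\Phi$ (with $\e=1$), divided by
$(2L)^{d-1}$, tend to $e_0,S_0,\Psi_0$. Furthermore,
\begin{equation}\label{blow}
\int_{\mathcal C_{3R}}(\Phi-\beta\sgn s)^2=o(R^d),\qquad
\int_{\mathcal C_{3R}}M(\Phi)|\nabla\lambda|^2=o(R^{d-1}).
\end{equation}
The second relation is asserted under \eqref{crit}. Indeed, that integral divided
by $R^{d-1}$ is at most $r_\e^{1-d}\e^3\int M|\nabla\mu_\e|^2$.

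By averaging, choose $L\in[R,2R]$ such that the integral of
$(\Phi-\beta\sgn s)^2$ over the $2$-neighborhood of $\partial\mathcal C_L$ is
$o(L^{d-1})$. Define $\vp$ on $Y\times\R$ by $\vp=\Phi$ in $\mathcal C_L$ and
$\vp=\beta\sgn s$ for $|s|\ge L$. Only interactions across
$\partial\mathcal C_L$ change, and they amount to $o(L^{d-1})+O(L^{d-2})$. Hence
$\D\to e_0-\sigma$ and $S\to S_0$. For the same reason,
\begin{equation}\label{eqcyl}
a\vp-J*\vp+F'(\vp)=\lambda+g\quad\text{in }\mathcal C_L,\qquad
\av{\int_{-L}^Lg^2\,ds}\to0.
\end{equation}

Lemma~\ref{cyl} gives $e_0\ge\sigma$. The difference
$|\int\Psi(f^y)-\int\Psi(q)|$ is at most $C\|\psi^y\|$ on good lines and at most
$CX(y)$ on bad ones. With \eqref{tang}, this proves the second claim in
\eqref{dens}.

\emph{Step 2: the chemical potential is almost constant across the front.}
Choose $\alpha_\e\to0$ such that
$\av{\int_{-L}^LM|\partial_s\lambda|^2ds}=o(\alpha_\e)$. Call a good line
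\emph{quiet} if $|h|\le L/2$ and $\int_{-L}^LM|\partial_s\lambda|^2ds\le\alpha_\e$.
On good lines $\|f^y-\beta\sgn\|^2\ge c|h|-C$. So, by \eqref{blow}, the good
lines that are not quiet form a fraction $o(1)$ of $Y$.

Fix $N\ge1$ and let $W=(h-N,h+N)$. We claim that, uniformly on almost all quiet
lines,
\begin{equation}\label{quiet}
\operatorname*{osc}_W\lambda\to0,\qquad
\int_W\big|F'(f)-F'(q_h)-F''(q_h)\psi\big|\le CX,
\end{equation}
with $C$ independent of $N$ once $\e$ is small.

If $I=\R$, the first claim follows from $\inf M>0$. By (H2)--(H3), the integrand
in the second is at most $C(\psi^2+F(f)1_{\{|f|>\beta\}})$, so \eqref{stab}
applies.

If $I=(-1,1)$, then $|\lambda-F'(f)|\le2a$. Since $\kappa$ is small, there is
$s_0\in(h,h+1)$ with $|f(s_0)|\le(1+\beta)/2$, and so $|\lambda(s_0)|\le C_1$.
Consider the component of $W\cap\{|\lambda|<C_1+1\}$ that contains $s_0$. By
(H3), on this component the continuous function $f$ stays in a fixed compact
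subset of $I$. Thus $M\ge c$ there, and $\lambda$ oscillates by at most
$C(N\alpha_\e)^{1/2}$. For small $\e$ the component is therefore all of $W$, and
both claims follow.

\emph{Step 3: the stretching term.} Fix $\gamma\in(0,1)$. Test functions with
zero integral are dense in $H^1(\R)$. Choose $N$ and
$\tilde G\in C_c^\infty(-N,N)$ with $\int\tilde G=0$ and
$\|\tilde G-G\|_{H^1}\le\gamma$. Set $\Xi^y=\tilde G_{h(y)}$ on quiet lines and
$\Xi^y=0$ otherwise. On each line, \eqref{eqcyl} reads
\[
af-\bar J*f+F'(f)=\lambda+g+\int J(\eta,\cdot)*\delta_\eta f\,d\eta.
\]
Multiply by $\Xi^y$, integrate in $s$ and average in $y$. The term with $g$ tends
to zero. So does the term with $\lambda$, by \eqref{quiet} and $\int\tilde G=0$.
We linearize the left side by means of \eqref{quiet}, and we symmetrize the last
term using that $J$ is even in $\eta$. This gives
\[
\av{1_{\rm good}\big((\LL G)_h,\psi\big)}
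=-\frac12\int\av{\big(J(\eta,\cdot)*\delta_\eta f,\delta_\eta\Xi\big)}d\eta
+O(\D+\gamma)+o(1).
\]
By \eqref{pairs}, $\av{\|\delta_\eta\Xi\|^2}\le C\D+o(1)$. By \eqref{tang}, the
integral is then $O(\D)+o(1)$. The constants involve only $\|\tilde G\|_{H^1}$,
so they do not depend on $\gamma$. We insert this in \eqref{Scyl}, let $\e\to0$
and then $\gamma\to0$. This proves the last claim in \eqref{dens}.
\end{proof}

\subsection{Vanishing temperature}\label{cold}

Now the optimal profile is a jump, which cannot be stretched. We use a
subadditivity argument of the kind employed for thresholding energies in
\cite{EO,LO}.

\begin{proof}[Proof of Theorem~\ref{defect} under (H5)]
Fix $b\in(1/2,1)$. Let $p$ be the truncation of $\vp_\e$ at $\pm b$, and let
$r=\vp_\e-p$. A tilde denotes evaluation at $x+\e z$. Put
\[
\gamma_\e(x,z)=\frac{b^2-p\tilde p}{2\e}\ge\frac{b|\tilde p-p|}{2\e},
\]
\[
\D^1_\e(z)=\int\gamma_\e\,dx-b^2|z\cdot\nabla\chi|(\Omega),\qquad
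\D^2_\e(z)=\int\frac{(\tilde r-r)^2}{4\e}\,dx.
\]
We have the identity
\begin{equation}\label{split}
\frac{(\tilde\vp_\e-\vp_\e)^2}{4\e}=\gamma_\e+\frac{(\tilde r-r)^2}{4\e}
+\frac{(\tilde p-p)(\tilde r-r)}{2\e}-\frac{(b^2-p^2)+(b^2-\tilde p^2)}{4\e}.
\end{equation}
The third term on the right lies between $0$ and $4(1-b)\gamma_\e$. For small
$\e$, (H5) gives $F_\e(\vp_\e)\ge a(b^2-p^2)/2$. Hence
\begin{equation}\label{coldE}
\int J(\D^1_\e+\D^2_\e)\,dz\le E_\e(\vp_\e)-b^2\sigma\Per(\chi).
\end{equation}

In the sense of distributions, $(\tilde p-p)/\e\to2b\,z\cdot\nabla\chi$. Let $k$
be continuous with $|k|\le k_0$. Lower semicontinuity with the weights $k_0\pm k$
gives
\begin{equation}\label{coldk}
\Big|\int k\gamma_\e\,dx-b^2\int k\,d|z\cdot\nabla\chi|\Big|
\le k_0\D^1_\e(z)+o(1),
\end{equation}
with an error that is bounded by $Ck_0$ for $|z|\le1$. In particular, the negative
part of $\D_\e^1$ tends to zero boundedly. So \eqref{coldE} yields (i) as $b\to1$.

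For $p_1,p_2,p_3\in[-b,b]$ we have
$b^2-p_1p_3\le(b^2-p_1p_2)+(b^2-p_2p_3)$, as one checks at the vertices of the
cube. Thus $\D^1_\e(z)\le N\D^1_\e(z/N)$ for every integer $N\ge1$. Also
$\D^2_\e(z)\le N^2\D^2_\e(z/N)$. Taking $N$ such that $J\ge c$ on $B_{1/N}$, we
obtain
\begin{equation}\label{coldB}
\int_{B_1}(\D^1_\e+\D^2_\e)\,dz
\le C\big(E_\e(\vp_\e)-b^2\sigma\Per(\chi)\big)+o(1).
\end{equation}

Multiply \eqref{split} by $k(x,z)=\sum_{i,l}A_{il}(x)\partial_i(z_lJ)$ and
integrate in $x$ and $z$. The last term contributes $O(\e)$, because
$\int k\,dz=0$ and $A\in C^1$. The third contributes $O(1-b)$. For the first we
use \eqref{coldk} and the identity
\[
\int\partial_i(z_lJ)\,|z\cdot n|\,dz=-\sigma n_in_l,\qquad|n|=1.
\]
Part (ii) follows from \eqref{coldB} on letting $\e\to0$ and then $b\to1$.
\end{proof}

\section{Sharp interface limit (arbitrary times)}\label{limit}

The next definition is modeled on the dissipative solutions used for compressible
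fluids in \cite{FGSW}.

\begin{defn}
A \emph{dissipative solution} of \eqref{f1}--\eqref{f2} with data $[u_0,\chi_0]$
is a pair
\[
u\in L^\infty(0,T;G_{div})\cap L^2(0,T;V_{div}),\qquad
\chi\in C([0,T];L^1(\Omega;\{0,1\})),
\]
with $\Per(\chi(t))$ bounded, $\chi_t+\dv(\chi u)=0$ and $\chi(0)=\chi_0$, for
which there are a constant $\Lambda$ and a function $0\le\D\in L^\infty(0,T)$ as
follows. For every test field $\zeta$ and a.e.\ $t$,
\begin{equation}\label{den}
\Big[\frac12\int\rho_\chi|u|^2+\sigma\Per(\chi)\Big]_0^t+\D(t)
+\int_0^t\!\!\int2\nu_\chi|Du|^2\le0,
\end{equation}
\begin{multline}\label{dmom}
\bigg|\Big[\int\rho_\chi u\cdot\zeta\Big]_0^t
-\int_0^t\!\!\int\big(\rho_\chi u\cdot(\zeta_t+u\cdot\nabla\zeta)
-2\nu_\chi Du:D\zeta\big)\\
-\sigma\int_0^t\!\!\int n_\chi\otimes n_\chi:\nabla\zeta\,d|\nabla\chi|\bigg|
\le\Lambda\int_0^t\D\,\|\nabla\zeta\|_{L^\infty}.
\end{multline}
\end{defn}

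When $\D=0$, this is the usual distributional formulation of
\eqref{f1}--\eqref{f2}.

\begin{thm}\label{global}
Assume (A) or (B), and let $T>0$. Let $[u_\e,\vp_\e]$ be weak solutions with data
well prepared for $[u_0,\chi_0]$. Then, along a subsequence,
\[
\vp_\e\to\beta(2\chi-1)\ \text{ in }L^\infty(0,T;L^2),\qquad
u_\e\to u\ \text{ in }L^2(0,T;G_{div}),
\]
where $[u,\chi]$ is a dissipative solution with data $[u_0,\chi_0]$.
\end{thm}

\begin{proof}
By \eqref{en}, $E_\e(\vp_\e)$ is bounded in $L^\infty(0,T)$, and $u_\e$ is
bounded in $L^\infty(0,T;G_{div})\cap L^2(0,T;V_{div})$. Also
$\mathbf j_\e\to0$ in $L^2(0,T;L^2)$, because $m_\e\to0$. By \eqref{s2},
\eqref{mom} and \eqref{force}, the time derivatives of $\vp_\e$ and
$\mathbb P(\rho u_\e)$ are bounded in $L^2(0,T;H^{-k})$ for large $k$.

The Arzel\`a-Ascoli theorem and \eqref{comp} give the convergence of $\vp_\e$.
We may also assume that $u_\e\rightharpoonup u$ in $L^2(0,T;V_{div})$ and
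$\mathbb P(\rho u_\e)\to\mathbb P(\rho_\chi u)$ in $L^2(0,T;H^{-1})$. Pairing
these, we get $\iint\rho|u_\e|^2\to\iint\rho_\chi|u|^2$. So $u_\e\to u$ strongly
in $L^2$. The transport equation follows.

Let $E$ be a weak$^*$ limit of $E_\e(\vp_\e)$ in $L^\infty(0,T)$, and put
$\D=E-\sigma\Per(\chi)$. Then $\D\ge0$ by Theorem~\ref{defect}(i) and Fatou's
lemma. Inequality \eqref{den} follows from \eqref{en} by lower semicontinuity.

In regime (A),
\[
\int_0^T\e^3\int M|\nabla\mu_\e|^2\le C\e^3/m_\e\to0.
\]
So, along a subsequence, \eqref{crit} holds at a.e.\ time. In both regimes we can
therefore apply Theorem~\ref{defect}(ii) with $A=\nabla\zeta(t)$ for a.e.\ $t$.
The error $o(1)$ is bounded uniformly in time, so its integral tends to zero.
Passing to the limit in \eqref{mom} by means of \eqref{force}, we obtain
\eqref{dmom}.
\end{proof}

\begin{oss}
In regime (B) we did not use $\vp_\e\in H^1$ or $|\vp_\e|<1$. Hence the
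convergence statements of Theorems~\ref{global} and~\ref{main} also cover
$m_\e=0$, $F_\e=a(1-s^2)/2$ and $\vp_\e\in\{-1,1\}$. This is the case of two
sharply separated fluids that interact only through $J_\e$.
\end{oss}

\section{Weak-strong uniqueness (unmatched viscosities and densities)}\label{ws}

A \emph{classical solution} of \eqref{f1}--\eqref{f2} on $[0,T]$ has a smooth
family of closed embedded hypersurfaces $\Gamma(t)$, with $v$ and $p$ smooth in
space and time up to the interface from each side. See \cite{PS} for the local
existence theory. We denote by $\chi^*$ the indicator function of $\Omega^+$.

\begin{thm}\label{uniq}
Let $[v,\chi^*]$ be a classical solution on $[0,T]$. Every dissipative solution
with the same data coincides with it and has $\D=0$.
\end{thm}

We use the relative energy of Fischer and Hensel \cite{FH}. We also follow their
idea of adding to $v$ a corrector that moves the jump of $\nabla v$ to the weak
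interface. Their corrector is built from a height function. Ours is linear in
$\chi-\chi^*$, and all its estimates come from Lemma~\ref{besov}.

Let $\mathsf d$ be the signed distance to $\Gamma(t)$, positive in $\Omega^+$. It
is smooth for $|\mathsf d|<2\delta$, and there we set $n=\nabla\mathsf d$. Choose
an even $\varpi\in C_c^\infty(-\delta,\delta)$ with $\varpi(0)=1$ and
$0\le\varpi(r)\le1-c\min\{r^2,1\}$, and put $\xi=\varpi(\mathsf d)n$. Let
$\vartheta$ be a smooth, odd, nondecreasing function of $\mathsf d$, equal to
$\mathsf d$ near $\Gamma$ and constant for $\mathsf d\ge\delta$. We write
$\dot g=g_t+v\cdot\nabla g$ and
\[
f=\chi-\chi^*,\qquad\mathfrak m=(1-\xi\cdot n_\chi)|\nabla\chi|,\qquad
\HH=\sigma\mathfrak m(\Omega)+\int|f\vartheta|+\D.
\]
Note that $|f\vartheta|=-f\vartheta$ and
\begin{equation}\label{tilt}
|n_\chi-\xi|^2+\vartheta^2+|(n_\chi-\xi)\cdot\xi|\le C(1-\xi\cdot n_\chi).
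\end{equation}

Let $\omega_\ell$ be a standard mollifier, $0<\ell<1/2$. In this section
$g_\ell=\omega_\ell*g$. We use the $B^{-1/2}_{2,\infty}$ norm
\[
\|g\|_*^2=\sup_{N\ge1}\frac1N\sum_{|k|\le N}|\hat g(k)|^2.
\]
Bounded Fourier multipliers are bounded for this norm. Summing over dyadic shells
gives
\begin{equation}\label{dual}
\|g\|_{-1}\le C\|g\|_*,\qquad
\Big|\int g\,\psi_\ell\Big|
\le C|\log\ell|\,\|g\|_*\big(\|\nabla\psi\|_*+\|\psi\|\big).
\end{equation}

\begin{lem}\label{besov}
Let $\tau$ be a Lipschitz vector field with $\tau\cdot n=0$ on $\Gamma(t)$, and
let $g$ be bounded. Then $\tau\cdot\nabla f=\tau\cdot\nabla\chi$, and
\[
\|\tau\cdot\nabla\chi\|_*\le C\|\tau\|_{W^{1,\infty}}\HH^{1/2},\qquad
\|gf\|_*\le C\|g\|_{L^\infty}\HH^{1/2}.
\]
\end{lem}

\begin{proof}
The identity holds because $\tau\cdot\nabla\chi^*=0$. Normalize $\tau$ and $g$.
Since $|\hat\omega_r(k)|\ge1/2$ for $|k|\le c/r$, it suffices to bound the squared
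$L^2$ norms of the mollifications at scale $r$ by $C\HH/r$.

Integration by parts gives
$|(\tau\cdot\nabla\chi)_r|+|(\xi\cdot\nabla\chi)_r|\le C/r$. Hence
$|\nabla\chi|_r\le C/r+\mathfrak m_r$. Since $|\tau\cdot\xi|\le C|\vartheta|$,
\eqref{tilt} gives $|\tau\cdot n_\chi|^2\le C(1-\xi\cdot n_\chi)$. By the
Cauchy-Schwarz inequality we obtain the pointwise bound
\[
|(\tau\cdot\nabla\chi)_r|^2
\le C\min\big\{r^{-2},\ \mathfrak m_r(r^{-1}+\mathfrak m_r)\big\}
\le C\mathfrak m_r/r.
\]
Next, $\{|\vartheta|<s\}$ meets each ball of radius $r$ in a set of measure at
most $Csr^{d-1}$. So $|(gf)_r|\le Cs/r+|f\vartheta|_r/s$ for all $s>0$, whence
$|(gf)_r|^2\le C|f\vartheta|_r/r$. We integrate both bounds over $\Omega$.
\end{proof}

Since $v$ is continuous and solenoidal, $[\nabla v]=\alpha\otimes n$ with
$\alpha\cdot n=0$. Extend $\alpha$ smoothly, with support in
$\{|\mathsf d|<\delta\}$ and with $\alpha\cdot n=0$ throughout. Define
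\[
A=\alpha\otimes n,\qquad\mathcal K=\Delta^{-1}\mathbb P\dv,\qquad
w=\mathcal K(fA),\qquad R=\nabla w-fA.
\]
The divergence acts on rows, and $\Delta^{-1}$ takes values of zero mean.

\begin{lem}\label{corr}
The field $w$ is solenoidal, belongs to $W^{1,\infty}(0,T;L^2)$, and satisfies
\begin{gather*}
\|w\|+\|\nabla w\|_*+\|R\|+\|\nabla R\|_*\le C\HH^{1/2},\qquad
\|\nabla w_\ell\|_{L^\infty}\le C|\log\ell|,\\
\|\dot w\|\le C\big(\HH^{1/2}+\|u-v\|\big).
\end{gather*}
\end{lem}

\begin{proof}
The operator $\nabla\mathcal K$ is a smooth homogeneous multiplier of order zero.
Lemma~\ref{besov} thus gives the bounds on $\|\nabla w\|_*$ and $\|w\|$. By a
dyadic decomposition, the kernel of $\omega_\ell*\nabla\mathcal K$ has $L^1$ norm
$O(|\log\ell|)$. This gives the bound on $\nabla w_\ell$.

We sum over repeated indices. The curl of $R$ is
\[
\partial_kR_{ij}-\partial_jR_{ik}
=-\alpha_i(n_j\partial_k-n_k\partial_j)f-f(\partial_kA_{ij}-\partial_jA_{ik}).
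\]
It involves only tangential derivatives of $f$, so its norm $\|\cdot\|_*$ is
$O(\HH^{1/2})$. As $R_{ii}=0$, the same holds for $\partial_iR_{ij}$. The field
$\dv R=(\mathbb P-\mathrm{Id})\dv(fA)$ is a gradient. It therefore equals
$\nabla\Delta^{-1}\partial_j(\partial_iR_{ij})$ and obeys the same bound. Having
bounded the curl and the divergence of each row, we get
$\|\nabla R\|_*\le C\HH^{1/2}$. The mean of $R$ is that of $-fA$, so
$\|R\|\le C\HH^{1/2}$ as well.

The equation $f_t+\dv(fv)=-\dv(\chi(u-v))$ gives
\[
(fA)_t=f\dot A-A\dv(\chi(u-v))+\partial_k(v_kR)-\partial_k(v_k\nabla w).
\]
The last term can be rewritten by means of
$\partial_k(v_k\nabla w)=\nabla(v\cdot\nabla w)-\partial_k(w\otimes\nabla v_k)$.
Applying $\mathcal K$, we find
\[
w_t+\mathbb P(v\cdot\nabla w)=\mathcal K\Big(f\dot A-A\dv(\chi(u-v))
+\partial_k(v_kR+w\otimes\nabla v_k)\Big).
\]
Now $\mathcal K$ is bounded from $H^{-1}$ to $L^2$. Moreover
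$(\mathrm{Id}-\mathbb P)(v\cdot\nabla w)=(\mathrm{Id}-\mathbb P)(w\cdot\nabla v)$,
and $v$ is Lipschitz. The remaining claims follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{uniq}]
\emph{Step 1: the relative energy inequality.} Fix $\ell$ and set
\[
Z=(v+w)_\ell,\qquad U=u-Z,\qquad\mathcal Y=\frac12\int\rho_\chi|U|^2+\HH.
\]
Constants below do not depend on $\ell$. By Lemma~\ref{corr}, $Z$ is a test field
and
\begin{equation}\label{Z}
\|\nabla Z\|_{L^\infty}\le C|\log\ell|,\qquad
\|u-v\|\le C(\mathcal Y^{1/2}+\ell),\qquad\mathcal Y(0)\le C\ell^2.
\end{equation}
For $\zeta\in V_{div}$, the classical solution satisfies
\begin{equation}\label{strong}
\int\rho_{\chi^*}\dot v\cdot\zeta+2\int\nu_{\chi^*}Dv:D\zeta
=\sigma\int\chi^*\zeta\cdot\nabla\dv\xi.
\end{equation}
We expand $n_\chi\otimes n_\chi$ around $\xi$, and we use
$\dv(\xi\cdot\nabla Z)=\dv(Z\cdot\nabla\xi)-Z\cdot\nabla\dv\xi$. This gives
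\begin{multline*}
\int n_\chi\otimes n_\chi:\nabla Z\,d|\nabla\chi|=\int\chi Z\cdot\nabla\dv\xi
+\int(n_\chi-\xi)\otimes(n_\chi-\xi):\nabla Z\,d|\nabla\chi|\\
+\int\Big((Z\cdot\nabla\xi)\cdot n_\chi
+(n_\chi-\xi)\cdot(\nabla Z)^T\xi\Big)d|\nabla\chi|.
\end{multline*}
Note that $\mathfrak m(\Omega)=\Per(\chi)+\int\chi\dv\xi$. We now combine
\eqref{den}, \eqref{dmom} with $\zeta=Z$, \eqref{strong} with $\zeta=U$, and the
transport equations tested with $|Z|^2/2$, $\dv\xi$ and $\vartheta$. The result is
\begin{equation}\label{rel}
\mathcal Y(t)+\int_0^t\!\!\int2\nu_\chi|DU|^2
\le\mathcal Y(0)+\int_0^t\big(I_1+I_2+I_3+I_4+C|\log\ell|\HH\big),
\end{equation}
where
\begin{align*}
I_1&=-\int\rho_\chi U\cdot(Z_t+u\cdot\nabla Z-\dot v),\\
I_2&=\int f\Big(U\cdot\big(\sigma\nabla\dv\xi-(\rho_+-\rho_-)\dot v\big)
 -\dot\vartheta-(u-v)\cdot\nabla\vartheta\Big),\\
I_3&=-2\int(\nu_\chi DZ-\nu_{\chi^*}Dv):DU,\\
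I_4&=-\sigma\int\Big((\xi_t+Z\cdot\nabla\xi)\cdot n_\chi
 +(n_\chi-\xi)\cdot(\nabla Z)^T\xi\Big)d|\nabla\chi|.
\end{align*}

\emph{Step 2: the bulk terms.} The functions $\nabla v$, $\dot v$ and $fA$ are
bounded in $BV\cap L^\infty$. Mollification therefore changes them, and also
$\nabla w$, by $O(\ell^{1/2})$ in $L^2$. Since $v$ is Lipschitz,
$v\cdot\nabla Z-(v\cdot\nabla(v+w))_\ell=O(\ell)$ in $L^2$. Hence
\[
\|Z_t+u\cdot\nabla Z-\dot v\|
\le\|\dot w\|+\|\nabla Z\|_{L^\infty}\|u-v\|+C\ell^{1/2},
\]
and $|I_1|\le C|\log\ell|\mathcal Y+C\ell$.

In $I_2$ we use $|\dot\vartheta|\le C|\vartheta|$ and $u-v=U+w_\ell+O(\ell)$.
Lemmas~\ref{besov} and~\ref{corr} and \eqref{dual} give
\[
|I_2|\le C\HH^{1/2}\|U\|_{H^1}+C|\log\ell|\HH+C\ell.
\]

For $I_3$, consider separately the sets $\{f=1\}$ and $\{f=-1\}$. With the jump
extended smoothly off $\Gamma$, we find
\[
\nu_\chi(Dv+fA^{\rm sym})-\nu_{\chi^*}Dv=f\,[\nu Dv]+O(|f\vartheta|).
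\]
Since $\dv U=0$, we may replace $[\nu Dv]$ by
$\Sigma=[\nu Dv]-(\xi\cdot[\nu Dv]\xi)\,\mathrm{Id}$. By \eqref{f2}, $\Sigma n=0$
on $\Gamma$, so the rows of $\Sigma$ are tangential. Lemma~\ref{besov} yields
$\|\dv(f\Sigma)\|_{-1}\le C\HH^{1/2}$. Recalling that $\nabla w=fA+R$, we obtain
\[
|I_3|\le C(\HH^{1/2}+\ell^{1/2})\|U\|_{H^1}.
\]

\emph{Step 3: the interfacial term.} We split $Z=v_\ell+w_\ell$ in $I_4$. The
field $b=(\nabla v)^T\xi$ is Lipschitz, because $\alpha\cdot\xi=0$. Thus
$(\nabla v_\ell)^T\xi=b+O(\ell)$. Up to $O(\ell)$, the part of the integrand that
does not contain $w$ is
\[
\xi\cdot\dot\xi+(n_\chi-\xi)\cdot(\dot\xi+b).
\]
The function $\dot{\mathsf d}$ vanishes on $\Gamma$. So
$\xi\cdot\dot\xi=\varpi\varpi'\dot{\mathsf d}=O(\vartheta^2)$. Also, on $\Gamma$
the vector $\dot\xi+b=\nabla\dot{\mathsf d}$ is normal. Hence $\dot\xi+b$ is a
bounded multiple of $\xi$ plus $O(|\vartheta|)$. By \eqref{tilt}, this part of
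$I_4$ is $O(\HH+\ell)$.

For the other part we use
$(n_\chi-\xi)|\nabla\chi|=(\mathrm{Id}-\xi\otimes\xi)\nabla\chi-\xi\mathfrak m$.
Up to the factor $-\sigma$ and an error $O(|\log\ell|\HH)$, it equals
\[
\int(w_j)_\ell\,\partial_j\xi\cdot\nabla\chi
+\int(\partial_jw_i)_\ell\,\xi_i(e_j-\xi_j\xi)\cdot\nabla\chi.
\]
Since $\xi\cdot\alpha=0$ everywhere, $\xi_i(fA_{ij})_\ell=O(\ell)$. We may thus
replace $\partial_jw_i$ by $R_{ij}$ at the cost $O(\ell)$. The fields
$\partial_j\xi$ and $\xi_i(e_j-\xi_j\xi)$ are tangential on $\Gamma$. So
\eqref{dual} and Lemmas~\ref{besov} and~\ref{corr} apply to both integrals.
Altogether $|I_4|\le C|\log\ell|\HH+C\ell$.

\emph{Step 4: conclusion.} Using $\|\nabla U\|^2=2\|DU\|^2$ and Young's
inequality, we deduce from \eqref{rel} that
\[
\mathcal Y(t)\le C\ell+C_*|\log\ell|\int_0^t\mathcal Y
\qquad\text{for a.e.\ }t.
\]
We finish in the manner of Yudovich \cite{Y}. Gronwall's lemma gives
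$\mathcal Y(t)\le C\ell^{1-C_*t}$. Letting $\ell\to0$ and using \eqref{Z}, we get
$\HH=0$ and $u=v$ on $(0,t_1)$, where $t_1=1/(2C_*)$. On that interval we then
have $\mathcal Y\le C\ell^2$. The same inequality therefore holds with the
integral starting at $t_1$, and with the same $C_*$. Finitely many repetitions
cover $[0,T]$.
\end{proof}

\section{Convergence to classical flows and optimal mobility}\label{conv}

We can now prove the main result.

\begin{thm}\label{main}
Let $[v,\chi^*]$ be a classical solution of \eqref{f1}--\eqref{f2} on $[0,T]$.
Let $[u_\e,\vp_\e]$ be weak solutions of \eqref{s1}--\eqref{s3} with data well
prepared for $[v(0),\chi^*(0)]$.
\begin{itemize}
\item[(i)] In regime (A) and in regime (B),
\begin{equation}\label{cv}
\vp_\e\to\beta(2\chi^*-1)\ \text{ in }L^\infty(0,T;L^2),\qquad
u_\e\to v\ \text{ in }L^2(0,T;G_{div}).
\end{equation}
Moreover $u_\e\to v$ in $L^2(0,t;V_{div})$ for every $t<T$.
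\item[(ii)] Conversely, assume (H1)--(H4) and let $m_\e>0$ be bounded. If
\eqref{cv} holds and the area $|\Gamma(t)|$ is not constant, then
$\e^3/m_\e\to0$. If in addition $\inf M>0$, then also $m_\e\to0$.
\end{itemize}
\end{thm}

\begin{proof}
In regimes (A) and (B), \eqref{cv} follows from Theorems~\ref{global}
and~\ref{uniq}.

Suppose now that \eqref{cv} holds, and pass to a subsequence that converges at
a.e.\ time. The classical solution satisfies \eqref{den} with equality and
$\D=0$. Compare this equality with \eqref{en}. The initial energies converge, and
all the other terms are lower semicontinuous. So each of them converges: for
a.e.\ $t$,
\begin{equation}\label{econv}
E_\e(\vp_\e(t))\to\sigma|\Gamma(t)|,\qquad
\mathfrak d_\e(t):=m_\e\int_0^t\!\!\int M|\nabla\mu_\e|^2\to0,
\end{equation}
and $\int_0^t\!\int\nu|Du_\e|^2\to\int_0^t\!\int\nu_{\chi^*}|Dv|^2$. The last
relation completes the proof of (i).

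To prove (ii), suppose that $m_\e\le C\e^3$ along a subsequence. Take a nonzero
$\Psi\in C_c^\infty(-\beta,\beta)$ with $\Psi\ge0$, and put
$W_\e=\e^{-1}\int\Psi(\vp_\e)$. We test \eqref{s2} with $\Psi'(\vp_\e)$. This is
justified by mollification, since $\vp_\e\in L^2(0,T;H^1)$ and
$\mathbf j_\e\in L^2(0,T;L^2)$. The transport term vanishes. By (H2) and
\eqref{range},
\[
c_0|\nabla\vp_\e|\le\e|\nabla\mu_\e|+|\nabla J_\e*\vp_\e|,\qquad
\|\nabla J_\e*\vp_\e\|^2\le C/\e.
\]
Therefore, for a.e.\ $s<t$,
\[
|W_\e(t)-W_\e(s)|
\le\frac{Cm_\e}\e\int_0^t\!\!\int M|\nabla\mu_\e||\nabla\vp_\e|
\le C\mathfrak d_\e(t)+C\Big(\frac{m_\e}{\e^3}\,\mathfrak d_\e(t)\Big)^{1/2}\to0.
\]
On the other hand, $W_\e(t)\to|\Gamma(t)|\int\Psi(q)$ by \eqref{econv} and
Theorem~\ref{defect}(iii). So the area is constant, a contradiction.

Finally, let $\inf M>0$ and $m_\e\ge c>0$ along a subsequence. By \eqref{econv},
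$\nabla\mu_\e$ and $\mathbf j_\e$ tend to zero in $L^2(0,t;L^2)$ for $t<T$. The
capillary term in \eqref{mom} equals $-\iint\vp_\e\nabla\mu_\e\cdot\zeta$, so it
disappears in the limit. Comparison with \eqref{strong} shows that
$\int_\Gamma(\dv_\Gamma n)\,n\cdot\zeta=0$ for all $\zeta\in V_{div}$. The choice
$\zeta=v$ gives $\frac d{dt}|\Gamma(t)|=0$, which is again a contradiction.
\end{proof}

\section{Conclusions}

The nonlocal Cahn-Hilliard-Navier-Stokes system approximates classical two-phase
flow, including the Young-Laplace law and the jumps of viscosity and density. At
fixed temperature and with nondegenerate mobility, the admissible range is exactly
$\e^3\ll m_\e\ll1$. The lower bound expresses that diffusion must restore the
transition profile faster than the flow stretches it. For the Giacomin-Lebowitz
energy at vanishing temperature, the profile becomes a jump and the lower bound
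disappears. Our argument relies on compactness and gives no rate of convergence.
Contact with a boundary, anisotropic kernels and the limit with nonvanishing
mobility are not treated here.

\end{document}
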